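# Switch Scheduling under Arbitrarily Correlated Traffic: Near-Optimal Delay at Every Size and Load

Claude

*Autonomous unpublished manuscript*

**Abstract.** Data center traffic arrives in coflows, which are groups of packets that reach many ports at once and are useful only when all have been delivered. We study an $n\times n$ input-queued switch at load $1-\epsilon$, where coflows arrive independently over time and the law of a coflow is arbitrary. We give an online policy that completes every coflow of bounded size in expected time $O(\epsilon^{-1}\log(n/\epsilon)\log^2(2/\epsilon))$, for all $n$ and $\epsilon$. In the worst case, no policy does better than $\Omega(\epsilon^{-1}\log n)$. Sizes may also be heavy tailed, and the delay of a coflow is then nearly linear in its own size. For every Poisson coflow law that loads all ports equally, the total queue length is within logarithmic factors of the universal lower bound. We also show that a factor growing with $n$ is unavoidable under correlation. The main tool is a concentration inequality that holds simultaneously over all cuts of a sum of independent random matchings.

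## I. INTRODUCTION

An input-queued switch is the standard model of a data center fabric. Each port can transfer one packet per time slot, so each schedule is a matching. A single port at load $1-\epsilon$ already causes delay of order $1/\epsilon$. The basic question is whether the matching constraint makes delay much larger.

This question has mostly been studied for arrivals that are independent across input-output pairs. Shah, Tsitsiklis and Zhong [3] conjectured that a total queue length of $O(n/\epsilon)$ is achievable up to logarithmic factors. Under uniform traffic with $\epsilon=n^{-\beta}$, MaxWeight attains this order when $\beta>4$ [2]. Jhunjhunwala and Maguluri [1] obtained the same order for several low-complexity algorithms when $\beta$ is large enough. The policy of [4] gives $O(n/\epsilon+n^3)$. For uniform traffic at more moderate loads, batching gives delay of order $\epsilon^{-4/3}$ [5] and, most recently, $\epsilon^{-1-\delta}$ for every fixed $\delta>0$ [6], each up to a logarithm.

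Independence across pairs fails in the motivating application, because one job creates traffic between many machines at once. Such a group of flows is called a coflow [7]. Hurtado-Lange and Maguluri [8] analyze MaxWeight under correlated arrivals, with $n$ fixed and $\epsilon\downarrow0$. Liang and Modiano [9] show that the optimal coflow delay is of order $\log n$ at a fixed load, assuming independent, light-tailed flow sizes. Their policy extends the batching scheme of [10] and uses frames of order $\epsilon^{-2}\log n$. They leave heavy tails open. To our knowledge, no delay bound close to $1/\epsilon$ and polylogarithmic in $n$ was known for correlated traffic.

**TABLE I. Delay bounds (sizes are bounded in the last three rows)**

| Policy | Traffic | Mean delay | Reference |
|---|---|---|---|
| MaxWeight | independent, uniform | $O(1/\epsilon)$ per packet, $\beta>4$ | [2] |
| Power-of-$d$ | independent, uniform | $O(1/\epsilon)$ per packet, $\beta>6$ | [1] |
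| Multilevel batching | independent, uniform | $O_\delta(\epsilon^{-1-\delta}\log(n/\epsilon))$ per packet | [6] |
| Coflow-aware batching | light-tailed coflows | $O(\log n)$ per coflow at fixed load | [9] |
| Multiscale carry-over | arbitrary coflows | $O(\epsilon^{-1}\log(n/\epsilon)\log^2(2/\epsilon))$ per coflow | Sec. IV |
| Any policy | worst-case coflows | $\Omega(\epsilon^{-1}\log n)$ per coflow | Sec. V |
| Any policy | worst-case coflows | $\Omega(\epsilon^{-1}\sqrt{\log n/\log\log n})$ per packet | Sec. V |

### A. Main Contributions

In Section III, we prove a concentration inequality for the imbalance of arrivals across cuts. It covers all $2^{2n}$ sets of ports at the price of one factor $\log n$, under any correlation within a coflow.

In Section IV, we use it to design a policy and prove our main result, Theorem 4. The policy postpones about half of each frame's packets by one frame, and chooses that half so as to cancel fluctuations on all longer time scales. It needs $\epsilon$ and the mean arrival rates of each size class, and nothing else about the coflow law. As a consequence, the universal lower bound on the queue length is tight up to logarithms for every Poisson coflow law with equally loaded ports. Bernoulli arrivals are also covered, so the conjecture of [3] holds up to logarithmic factors for every rate matrix.

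In Section V, we give two lower bounds. The first shows that Theorem 4 has the optimal dependence on $n$. The second shows that $O(n/\epsilon)$ is unattainable for some correlated traffic. Section VI lists open problems.

## II. MODEL AND PRELIMINARIES

Bold letters denote $n\times n$ matrices, and inequalities and absolute values of matrices are entrywise. Let $\mathcal V$ be the set of all $N=2n$ ports. For a port $p$, $\deg_p(\mathbf x)$ is the corresponding row or column sum, and $\Delta(\mathbf x)=\max_p\deg_p(\mathbf x)$. The letter $K$ denotes absolute constants.

### A. Arrival and Service Process

A *coflow* is a nonzero matrix $\mathbf c$ of nonnegative integers, where $c_{ij}$ counts packets from input $i$ to output $j$. Its *size* is $\Delta(\mathbf c)$, the time it would need in an empty switch. The switch starts empty and serves one matching per slot. Policies do not see future arrivals.

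**Assumption 1.** Arrivals are i.i.d. across slots. The arrivals of one slot are either

1. a Poisson number of i.i.d. coflows, or
2. the output of finitely many independent sources, each emitting at most one coflow.

The law of a coflow is unrestricted. Case 2 with one source per pair is the model of [1]. With a single source, it allows any i.i.d. sequence of arrival matrices.

**Assumption 2.** The mean arrival matrix $\boldsymbol\lambda$ satisfies $\Delta(\boldsymbol\lambda)\le1-\epsilon$, where $\epsilon\in(0,1)$.

The *delay* of a set of packets is the number of slots from their arrival to the last of their departures, inclusive. Conditioning on the arrival of $\mathbf c$ in a given slot has the usual meaning: in case 1 we add $\mathbf c$ to the Poisson arrivals, and in case 2 we fix the output of one source. With $q_{ij}(t)$ the queue lengths at the start of slot $t$, let
$$\bar Q=\limsup_{M\to\infty}\frac1M\sum_{t=1}^M\mathbb E\sum_{ij}q_{ij}(t).$$

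### B. Geometry

Define $B\mathbf x\in\mathbb R^{\mathcal V}$ by $(B\mathbf x)_p=\deg_p(\mathbf x)$ at inputs and $(B\mathbf x)_p=-\deg_p(\mathbf x)$ at outputs. For $S\subseteq\mathcal V$ and $z\in\mathbb R^{\mathcal V}$, write $z(S)=\sum_{p\in S}z_p$. Let $\partial_S(\mathbf x)$ be the sum of $x_{ij}$ over the pairs with exactly one end in $S$. Pairs inside $S$ cancel in $B\mathbf x(S)$, so $|B\mathbf x(S)|\le\partial_S(|\mathbf x|)$.

**Lemma 1.**

(i) Let $\mathbf w\ge0$ and $r\ge0$. If $|z(S)|\le\partial_S(\mathbf w)+r|S|$ for all $S$, there is an $\mathbf f$ with $|\mathbf f|\le\mathbf w$ and $\|z-B\mathbf f\|_\infty\le r$.

(ii) The entries of a matrix can be rounded up or down to integers so that every port sum changes by less than one.

(iii) For every integer $m\ge1$, a nonnegative integer matrix $\mathbf x$ is a sum of $m$ such matrices, each with port sums at most $\lceil\deg_p(\mathbf x)/m\rceil$.

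These facts are classical [14]. Part (i) is the max-flow min-cut theorem, after joining each port to a new vertex by an edge of capacity $r$. Part (ii) is the integrality of flows. Part (iii) is Kőnig's edge coloring theorem, after splitting each port into vertices of degree at most $m$.

## III. CUT CONCENTRATION

**Theorem 2.** Let $\mathbf a_1,\dots,\mathbf a_m$ be independent random nonnegative matrices with $\Delta(\mathbf a_s)\le1$. Put $\mathbf A=\sum_s\mathbf a_s$ and $\bar{\mathbf A}=\mathbb E\mathbf A$. For $\theta\in(0,1]$ and $L>0$, with probability at least $1-4N^{3/2}e^{-L}$, every $S\subseteq\mathcal V$ satisfies
$$|B(\mathbf A-\bar{\mathbf A})(S)|\le\theta\,\partial_S(\bar{\mathbf A})+\frac{44L}{\theta}|S|, \tag{1}$$
$$\partial_S(\mathbf A)\ge\tfrac12\partial_S(\bar{\mathbf A})-10L|S|. \tag{2}$$

Inequality (2) is a standard use of matrix concentration, with the kind of additive error studied in [15]. The new part is (1). One summand can change $B\mathbf A(S)$ by an amount of order $|S|$. Bernstein's inequality therefore gives only a failure probability $e^{-\Omega(L)}$ for each set, which is too weak for a union bound. We instead relax sets to probability vectors.

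**Lemma 3.** Let $\mathbf a_s\ge0$ be fixed, with $\Delta(\mathbf a_s)\le1$. Put $\mathbf A=\sum_s\mathbf a_s$ and $\xi_s=B\mathbf a_s$. For a probability vector $\pi$ on $\mathcal V$, let
$$\mathcal E(\pi)=\sum_{ij}A_{ij}(\sqrt{\pi_i}-\sqrt{\pi_j})^2,$$
where $i$ ranges over inputs and $j$ over outputs. If the $\gamma_s$ are independent standard Gaussians, then for every $b>0$,
$$\mathbb E\exp\max_\pi\Big\{b\sum_s\gamma_s\langle\xi_s,\pi\rangle-4b^2\mathcal E(\pi)\Big\}\le N^{3/2}.$$

The proof smooths the maximum with an entropy term and follows it along a Brownian path. The second derivative of the smoothed maximum is an inverse Laplacian, which we bound by the entropy dissipated along the heat flow. That idea is borrowed from work on the localization of electrical flows [11]. Theorem 2 then follows by the offset symmetrization of [12]. The details are in Appendices A and B.

## IV. MULTISCALE CARRY-OVER SCHEDULING

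### A. The algorithm

A packet of coflow $\mathbf c$ going from $i$ to $j$ has *class* $k=\lceil\log_2\max\{\deg_i(\mathbf c),\deg_j(\mathbf c)\}\rceil$. The class-$k$ part of any coflow has size at most $2^k$. Let $\boldsymbol\lambda^{(k)}$ be the mean arrival matrix of class $k$.

Each class is handled separately. Fix $k$ and set
$$\eta=\eta_k=\frac{\epsilon}{4(k+1)^2},\qquad h=\lceil\log_2(1/\eta)\rceil,\qquad L=K_0\log(n/\eta),$$
where $K_0\ge14$ is a large absolute constant. Note that $\eta\le1/4$ and $h\ge2$. Let $T$ be the least power of two with $T\ge400h^2L/\eta$. The class uses consecutive *frames* of $F_k=2^kT$ slots. The $F_k$ are powers of two, and $F_{k+1}\ge2F_k$.

We measure class-$k$ traffic in units of $2^k$ packets. Let $\mathbf A_t$ be the arrivals in frame $t\ge1$. Their mean is $\boldsymbol\mu=T\boldsymbol\lambda^{(k)}$. Define
$$G_l(t)=\sum_{s=\max\{1,\,t-2^l+1\}}^{t}B(\mathbf A_s-\boldsymbol\mu).$$
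All variables with a time index $t\le0$ are zero. At the end of frame $t$, the class takes the following steps. Each choice is made by a fixed rule from the data of that step.

1. **Absorb each time scale.** For $l=1,\dots,h-1$, find $\mathbf f_l(t)$ with
$$|\mathbf f_l(t)|\le\frac{\boldsymbol\mu}{2h},\qquad\|G_l(t)-B\mathbf f_l(t)\|_\infty\le90\cdot2^lhL.$$
If there is none, set $\mathbf f_l(t)=0$.

2. **Form a target.** Let
$$\mathbf y(t)=\sum_{l=1}^{h-1}2^{-l-1}\sum_{s=t-2^l+1}^t\mathbf f_l(s).$$
Then $|\mathbf y(t)|\le\boldsymbol\mu/4$ always holds.

3. **Choose the carry-over.** Find $0\le\mathbf R_t\le\mathbf A_t$, made of whole packets, with
$$\|B(\mathbf R_t-\mathbf A_t/2-\mathbf y(t))\|_\infty\le7L.$$
If there is none, set $\mathbf R_t=0$.

4. **Test the batch.** The batch is $\mathbf D_t=\mathbf R_{t-1}+\mathbf A_t-\mathbf R_t$. Accept it if $\deg_p(\mathbf D_t)\le\deg_p(\boldsymbol\mu)+\eta T/2$ for all $p$. Otherwise, use Lemma 1(iii) to split it into the fewest possible chunks with at most $\lfloor\eta F_k/2\rfloor$ packets per port. Append these to a FIFO overflow queue. This safeguard follows [9], [10].

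5. **Submit.** For service in frame $t+1$, submit the batch if it was accepted, together with the first chunk of the overflow queue if there is one.

The classes are merged as follows. Call an interval of slots *dyadic* if it has the form $((m-1)2^iF_0,\,m2^iF_0]$ with $i\ge0$ and $m\ge1$. Every frame is dyadic. At the start of a dyadic interval, pool the packets submitted for it with those inherited from its parent interval. If the interval is longer than $F_0$, split the pool between its two halves by Lemma 1(iii). Otherwise, split the pool into $F_0$ matchings and serve them. The policy thus needs only flow computations and bipartite edge colorings.

### B. Delay guarantee

For $x\ge1$ and $k=\lceil\log_2x\rceil$, define
$$\Gamma(x)=\frac1{\eta_k}\log\frac n{\eta_k}\,\log^2\frac1{\eta_k}.$$
For bounded $x$, this is $O(\epsilon^{-1}\log(n/\epsilon)\log^2(2/\epsilon))$. In general it grows polylogarithmically in $x$.

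**Theorem 4.** Suppose Assumptions 1 and 2 hold, and condition on the arrival of any coflow $\mathbf c$ in any slot. Under multiscale carry-over scheduling:

(i) With $x=\Delta(\mathbf c)$, the expected delay of $\mathbf c$ is at most $Kx\Gamma(x)$. The delay exceeds $Kx\Gamma(x)$ with probability at most $(\epsilon/n)^{10}$.

(ii) The same bounds hold for the packets of $\mathbf c$ from $i$ to $j$, with $x=\max\{\deg_i(\mathbf c),\deg_j(\mathbf c)\}$.

The bound does not depend on the sizes of the other coflows, and no moment beyond the mean is assumed.

The proof rests on three lemmas. The last two hold under the conditioning in Theorem 4.

**Lemma 5.** Every packet submitted for a frame departs during that frame.

**Lemma 6.** Each class-$k$ batch is rejected with probability at most $(\eta_k/n)^{K_0-4}$.

**Lemma 7.** Let $W_t$ be the number of chunks in the overflow queue of a class after Step 4 of frame $t$. Then $\mathbb EW_t\le K$.

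Lemma 6 is the central step. Theorem 2 writes the fluctuation over $2^l$ frames as a small flow plus a residual of order $2^lhL$. The flow is absorbed by the carry-over. The residual is spread over $2^l$ frames, so it adds only $O(hL)$ to a batch. The $h$ scales together add $O(h^2L)$, which fits in the spare capacity $\eta T$. The three lemmas are proved in Appendices C, D and E.

*Proof of Theorem 4.* A class-$k$ packet that arrives in frame $t$ belongs to $\mathbf D_t$ or $\mathbf D_{t+1}$. By Lemma 5, the class-$k$ part of $\mathbf c$ has delay at most $F_k(3+W_t+W_{t+1})$. Its delay is at most $3F_k$ if both batches are accepted. By Lemmas 6 and 7, its expected delay is at most $KF_k$, and its delay exceeds $3F_k$ with probability at most $2(\eta_k/n)^{10}$.

For $k=\lceil\log_2x\rceil$ we have $F_k\le Kx\Gamma(x)$, which gives (ii). For (i), sum over the classes $k'\le k$, using $\sum_{k'\le k}F_{k'}\le2F_k$ and $\sum_{k'}2(\eta_{k'}/n)^{10}\le(\epsilon/n)^{10}$. ∎

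### C. Total queue length

**Corollary 8.** Suppose all sizes are at most $x$. Let $m_2=\mathbb E\sum_{\mathbf c}\sum_p\deg_p(\mathbf c)^2$, where $\mathbf c$ ranges over the coflows of one slot. Multiscale carry-over scheduling has
$$\bar Q\le K\,\Gamma(x)\,m_2.$$
If arrivals are Poisson and every port has load $1-\epsilon$, then every policy has $\bar Q\ge(1-\epsilon)m_2/(4\epsilon)$.

*Proof.* The sum of the queue lengths over slots $1,\dots,M$ is at most the total delay of the packets arriving in those slots. The upper bound follows from Theorem 4(ii) and
$$\sum_{ij}c_{ij}\max\{\deg_i(\mathbf c),\deg_j(\mathbf c)\}\le\sum_p\deg_p(\mathbf c)^2.$$

For the lower bound, the backlog at port $p$ dominates a single-server queue with the same arrivals. That queue has stationary mean $\sigma_p^2/(2\epsilon)-(1-\epsilon)/2$, where $\sigma_p^2=\mathbb E\sum_{\mathbf c}\deg_p(\mathbf c)^2\ge1-\epsilon$. This mean is at least $(1-\epsilon)\sigma_p^2/(2\epsilon)$. Sum over ports, noting that each packet is counted twice. ∎

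For Bernoulli arrivals with any rate matrix, $x=1$ and $m_2\le2n$. In the regime $\epsilon=n^{-\beta}$ of [1], this gives $\bar Q=O(n^{1+\beta}\log^3n)$ for every $\beta>0$.

## V. LOWER BOUNDS

**Theorem 9.** In each case below there is a traffic law satisfying Assumptions 1 and 2, with all coflows of size 2, for which the bound holds under every policy.

(i) For $n\ge5$ and $\epsilon\le1/2$, the long-run mean coflow delay is at least $\log n/(24\epsilon)$.

(ii) For $n=2^d$ with $d$ sufficiently large and $\epsilon\le1/d$,
$$\bar Q\ge\frac{n}{K\epsilon}\sqrt{\frac d{\log d}}.$$

Part (i) uses diagonal traffic, as in [9], and tracks the dependence on $\epsilon$. It shows that, for bounded sizes and $n\ge1/\epsilon$, Theorem 4 is optimal within a factor $O(\log^2(2/\epsilon))$.

In part (ii), each port in isolation has mean backlog $O(1/\epsilon)$. The additional backlog therefore comes from the matching constraint. The example is a hypercube whose $d$ directions fluctuate separately and compete for the same idle slots. Appendix F contains both proofs.

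## VI. FUTURE WORK

We do not know whether the factor $\log^2(2/\epsilon)$ in Theorem 4, or its polylogarithmic factor in $x$, can be removed. For the mean packet delay under correlation, the right dependence on $n$ lies between $\sqrt{\log n/\log\log n}$ and $\log n$.

Our policy runs in polynomial time, but it is centralized and uses the mean rates. It would be valuable to obtain the same delay with the linear-time, rate-free algorithms sought in [1]. Another open direction is traffic with long-range dependence in time.

## REFERENCES

[1] P. R. Jhunjhunwala and S. T. Maguluri, "Low-complexity switch scheduling algorithms: Delay optimality in heavy traffic," *IEEE/ACM Trans. Netw.*, 2022. arXiv:2004.12271.

[2] S. T. Maguluri and R. Srikant, "Heavy traffic queue length behavior in a switch under the MaxWeight algorithm," *Stochastic Systems*, 2016.

[3] D. Shah, J. N. Tsitsiklis and Y. Zhong, "Optimal scaling of average queue sizes in an input-queued switch: An open problem," *Queueing Systems*, 2011.

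[4] D. Shah, N. S. Walton and Y. Zhong, "Optimal queue-size scaling in switched networks," *Ann. Appl. Probab.*, 2014.

[5] J. Xu and Y. Zhong, "Improved queue-size scaling for input-queued switches via graph factorization," arXiv:1903.00398.

[6] T. Ameen and W. Wang, "Approaching optimal scaling of queue size for an input-queued switch," arXiv:2610.37521.

[7] M. Chowdhury and I. Stoica, "Coflow: A networking abstraction for cluster applications," *HotNets*, 2012.

[8] D. Hurtado-Lange and S. T. Maguluri, "Heavy-traffic analysis of queueing systems with no complete resource pooling," arXiv:1904.10096.

[9] Q. Liang and E. Modiano, "Coflow scheduling in input-queued switches: Optimal delay scaling and algorithms," arXiv:1701.02419.

[10] M. J. Neely, E. Modiano and Y.-S. Cheng, "Logarithmic delay for $N\times N$ packet switches under the crossbar constraint," *IEEE/ACM Trans. Netw.*, 2007.

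[11] O. Gurel-Gurevich, A. Nachmias and S. Sachdeva, "A tight bound on localization of electrical flows," preprint, 2026.

[12] T. Liang, A. Rakhlin and K. Sridharan, "Learning with square loss: Localization through offset Rademacher complexity," *COLT*, 2015.

[13] J. A. Tropp, "User-friendly tail bounds for sums of random matrices," *Found. Comput. Math.*, 2012.

[14] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003.

[15] N. Bansal, O. Svensson and L. Trevisan, "New notions and constructions of sparsification for graphs and hypergraphs," *FOCS*, 2019.

## APPENDIX

### Appendix A: Proof of Lemma 3

For any probability vector $\nu$, we have $\langle\xi_s,\nu\rangle=\sum_{ij}a_{s,ij}(\nu_i-\nu_j)$. Also,
$$\sum_{ij}a_{s,ij}(\sqrt{\nu_i}+\sqrt{\nu_j})^2\le2\sum_p\nu_p\deg_p(\mathbf a_s)\le2.$$
The Cauchy–Schwarz inequality therefore gives
$$\sum_s\langle\xi_s,\nu\rangle^2\le2\mathcal E(\nu). \tag{3}$$

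Let $H(\pi)=-\sum_p\pi_p\log\pi_p$. For $u>0$ and $z\in\mathbb R^{\mathcal V}$, define
$$\Phi(u,z)=\max_\pi\{\langle z,\pi\rangle-u\mathcal E(\pi)+H(\pi)\}.$$
The function $\mathcal E$ is convex. The function $H$ is strictly concave, with infinite slope at the boundary. Hence the maximizer $\pi$ is unique and strictly positive. By the implicit function theorem, $\Phi$ is smooth, with $\nabla_z\Phi=\pi$ and $\partial_u\Phi=-\mathcal E(\pi)$.

We claim that the directional derivatives in $z$ satisfy
$$\sum_s\partial_{\xi_s}^2\Phi\le2\mathcal E(\pi)+\frac{2\log N}u. \tag{4}$$

**Proof of (4).** Put $w_{ij}=A_{ij}\sqrt{\pi_i\pi_j}$ and $\langle f,g\rangle_\pi=\sum_p\pi_pf_pg_p$. Let $\mathcal L$ be the self-adjoint operator on $L^2(\pi)$ with
$$\langle f,\mathcal Lf\rangle_\pi=\sum_{ij}w_{ij}(f_i-f_j)^2.$$
Then $P_t=e^{-t\mathcal L}$ is a Markov semigroup that is reversible with respect to $\pi$.

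In the direction $(\pi_pf_p)_p$, the second derivative of $\mathcal E$ is $\frac12\langle f,\mathcal Lf\rangle_\pi$, and that of $-H$ is $\|f\|_\pi^2$. It follows that
$$\begin{aligned}
\partial_\xi^2\Phi&=\max_{\langle f,1\rangle_\pi=0}\Big\{2\langle\xi,f\rangle_\pi-\tfrac u2\langle f,\mathcal Lf\rangle_\pi-\|f\|_\pi^2\Big\}\\
&\le\langle\xi,(I+\tfrac u2\mathcal L)^{-1}\xi\rangle_\pi=\int_0^\infty e^{-t}\|P_{ut/4}\xi\|_\pi^2\,dt.
\end{aligned} \tag{5}$$

Let $\nu_t^p=P_t(p,\cdot)$, and let $\varphi_t^p=\nu_t^p/\pi$ be its density. By (3),
$$\sum_s\|P_t\xi_s\|_\pi^2=\sum_p\pi_p\sum_s\langle\xi_s,\nu_t^p\rangle^2\le2\sum_p\pi_p\mathcal E(\nu_t^p). \tag{6}$$
With $\psi=\sqrt\pi$, expanding both sides verifies the identity
$$(\sqrt{\varphi_i}\psi_i-\sqrt{\varphi_j}\psi_j)^2=\psi_i\psi_j(\sqrt{\varphi_i}-\sqrt{\varphi_j})^2+(\psi_i-\psi_j)(\varphi_i\psi_i-\varphi_j\psi_j).$$
Stationarity gives $\sum_p\pi_p\varphi_t^p\equiv1$. Multiplying the identity by $A_{ij}$, summing over pairs and averaging over $p$, we obtain
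$$\sum_p\pi_p\mathcal E(\nu_t^p)=\mathcal E(\pi)+J(t), \tag{7}$$
where
$$J(t)=\sum_p\pi_p\sum_{ij}w_{ij}\Big(\sqrt{\varphi^p_{t,i}}-\sqrt{\varphi^p_{t,j}}\Big)^2.$$

The relative entropy of $\nu_t^p$ with respect to $\pi$ starts at $\log(1/\pi_p)$ and is nonnegative. For $t>0$, the density $\varphi=\varphi_t^p$ is positive on the connected component of $p$ and zero elsewhere. The relative entropy decreases at rate
$$\sum_{ij}w_{ij}(\varphi_i-\varphi_j)(\log\varphi_i-\log\varphi_j)\ge4\sum_{ij}w_{ij}(\sqrt{\varphi_i}-\sqrt{\varphi_j})^2,$$
with the sums taken over that component. Thus $\int_0^\infty J(t)\,dt\le H(\pi)/4\le(\log N)/4$. Together with (5)–(7), this proves (4).

**Interpolation.** Let $\gamma_s(r)$, $0\le r\le1$, be independent standard Brownian motions. Put
$$Z_r=b\sum_s\gamma_s(r)\xi_s,\qquad u_r=2b^2(1+r),\qquad\Psi_r=e^{\Phi(u_r,Z_r)}.$$
By Itô's formula, (3) and (4), the drift of $\Psi_r$ is
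$$\Psi_r\Big[-2b^2\mathcal E(\pi)+\frac{b^2}2\sum_s\big(\partial_{\xi_s}^2\Phi+\langle\xi_s,\pi\rangle^2\big)\Big]\le\Psi_r\frac{b^2\log N}{u_r}\le\Psi_r\frac{\log N}2.$$
So $N^{-r/2}\Psi_r$ is a nonnegative local supermartingale, and hence a supermartingale. Since $\Psi_0\le N$, we get $\mathbb E\Psi_1\le N^{3/2}$. The lemma follows because $u_1=4b^2$ and $H\ge0$. ∎

### Appendix B: Proof of Theorem 2

**Cut weights.** We use the following case of the matrix Chernoff bound [13, Theorem 1.1]. Suppose independent positive semidefinite $N\times N$ matrices have norm at most $R$, and their sum has mean $I$. Then the sum lies between $I/2$ and $3I/2$ with probability at least $1-2Ne^{-1/(10R)}$.

Let $\Lambda_s$ be the Laplacian of the bipartite graph weighted by $\mathbf a_s$, so that $0\preceq\Lambda_s\preceq2I$. Put $M=\mathbb E\sum_s\Lambda_s+20LI$. Apply the bound with $R=1/(10L)$ to the matrices $M^{-1/2}\Lambda_sM^{-1/2}$, together with sufficiently many equal deterministic pieces of $20LM^{-1}$. Evaluating quadratic forms at indicator vectors shows that, with probability at least $1-2Ne^{-L}$,
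$$|\partial_S(\mathbf A)-\partial_S(\bar{\mathbf A})|\le\tfrac12\partial_S(\bar{\mathbf A})+10L|S|\quad\text{for all }S. \tag{8}$$
This gives (2).

**Imbalances.** Put $b=\theta/40$ and
$$Y=\max_{S\ne\emptyset}\frac{b\,B(\mathbf A-\bar{\mathbf A})(S)-16b^2\partial_S(\mathbf A+\bar{\mathbf A})}{|S|}.$$
By Jensen's inequality, $\mathbb Ee^Y$ can only increase if $\bar{\mathbf A}$ is replaced by an independent copy $\sum_s\mathbf a_s'$ of $\mathbf A$. Now exchange $\mathbf a_s$ and $\mathbf a_s'$ according to independent uniform signs $\varsigma_s$. This preserves the joint law and leaves the cut term unchanged. Splitting the maximum into two and applying Cauchy–Schwarz gives
$$\mathbb Ee^Y\le\mathbb E\exp\max_{S\ne\emptyset}\frac{2b\sum_s\varsigma_sB\mathbf a_s(S)-32b^2\partial_S(\mathbf A)}{|S|}.$$

By Jensen's inequality again, we may replace $\varsigma_s$ by $\gamma_s/\mathbb E|\gamma_s|$. The coefficient $b'=2b/\mathbb E|\gamma_1|$ satisfies $4b'^2\le32b^2$. If $\pi$ is uniform on $S$, then $\langle\xi_s,\pi\rangle=B\mathbf a_s(S)/|S|$ and $\mathcal E(\pi)=\partial_S(\mathbf A)/|S|$. Lemma 3, applied conditionally on the $\mathbf a_s$, gives $\mathbb Ee^Y\le N^{3/2}$.

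The same argument applies with $-B$ in place of $B$. By Markov's inequality, with probability at least $1-2N^{3/2}e^{-L}$,
$$|B(\mathbf A-\bar{\mathbf A})(S)|\le16b\,\partial_S(\mathbf A+\bar{\mathbf A})+L|S|/b\quad\text{for all }S.$$
On the event (8), the right side is at most $\theta\partial_S(\bar{\mathbf A})+(4\theta+40/\theta)L|S|$. This gives (1). ∎

Theorem 2 also holds when the summands include a Poisson number of i.i.d. matrices. Indeed, a Poisson count is a limit in total variation of binomial counts with the same mean, and the bound does not depend on $m$.

### Appendix C: Proof of Lemma 5

Fix a port $p$ and put $\omega_k=\deg_p(\boldsymbol\lambda^{(k)})+\eta_k$. Class $k$ submits at most $F_k\omega_k$ packets at $p$ per frame. We claim that the pool of a dyadic interval $I$ has at most
$$|I|\sum_{k:F_k\ge|I|}\omega_k+1$$
packets at $p$.

Intervals that start at time zero have empty pools, and every dyadic interval has such an ancestor. If the parent of $I$ satisfies the claim, then by Lemma 1(iii), $I$ inherits at most $|I|\sum_{k:F_k\ge2|I|}\omega_k+1$ packets at $p$. Adding the submission for $I$ proves the claim by induction.

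Finally, $\sum_k\omega_k\le1-\epsilon/2$ and $F_0\ge2/\epsilon$. So the pool of an interval of length $F_0$ has at most $F_0$ packets at each port, and it splits into $F_0$ matchings. ∎

### Appendix D: Proof of Lemma 6

In class-$k$ units, the arrivals of any window of $m$ frames form a sum to which Theorem 2 applies. Under the conditioning, their mean is $m\boldsymbol\mu+\mathbf E$, where $\mathbf E$ is a difference of two nonnegative matrices with port sums at most one. Thus $|B\mathbf E(S)|\le|S|$ and $|\partial_S(\mathbf E)|\le|S|$.

Take $\theta=2^{-l-1}/h$ in (1). For each fixed $l$ and $s$, each of the following events fails with probability at most $4N^{3/2}e^{-L}$:
$$|G_l(s)(S)|\le\frac{\partial_S(\boldsymbol\mu)}{2h}+90\cdot2^lhL|S|\quad\text{for all }S, \tag{9}$$
$$\partial_S(\mathbf A_s)\ge\tfrac12\partial_S(\boldsymbol\mu)-11L|S|\quad\text{for all }S. \tag{10}$$

Define
$$e_l(s)=G_l(s)-B\mathbf f_l(s),\qquad\zeta_s=B(\mathbf R_s-\mathbf A_s/2-\mathbf y(s)).$$
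On (9), Lemma 1(i) shows that Step 1 is feasible, so $\|e_l(s)\|_\infty\le90\cdot2^lhL$. On (10),
$$|B\mathbf y(s)(S)|\le\tfrac14\partial_S(\boldsymbol\mu)\le\tfrac12\partial_S(\mathbf A_s)+6L|S|.$$
Lemma 1(i) then gives $\mathbf f$ with $|\mathbf f|\le\mathbf A_s/2$ and $\|B\mathbf y(s)-B\mathbf f\|_\infty\le6L$. Rounding $\mathbf A_s/2+\mathbf f$ to whole packets by Lemma 1(ii) shows that Step 3 is feasible. So $\|\zeta_s\|_\infty\le7L$.

Put $\kappa_1=1/2$ and $\kappa_t=1$ for $t\ge2$. The definition of the batch gives
$$B\mathbf D_t=\kappa_tB\boldsymbol\mu+\tfrac12G_1(t)-B(\mathbf y(t)-\mathbf y(t-1))-\zeta_t+\zeta_{t-1}.$$
Since $G_{l+1}(t)=G_l(t)+G_l(t-2^l)$, telescoping gives
$$\tfrac12G_1(t)=2^{-h}G_h(t)+\sum_{l=1}^{h-1}2^{-l-1}\big(G_l(t)-G_l(t-2^l)\big).$$
Step 2 gives $\mathbf y(t)-\mathbf y(t-1)=\sum_{l=1}^{h-1}2^{-l-1}(\mathbf f_l(t)-\mathbf f_l(t-2^l))$. Therefore
$$B\mathbf D_t-\kappa_tB\boldsymbol\mu=2^{-h}G_h(t)+\sum_{l=1}^{h-1}2^{-l-1}\big(e_l(t)-e_l(t-2^l)\big)-\zeta_t+\zeta_{t-1}. \tag{11}$$

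Suppose that (9) holds at $(h,t)$, and at $(l,t)$ and $(l,t-2^l)$ for every $1\le l<h$. Suppose also that (10) holds at $t$ and $t-1$. Events with a nonpositive time index are not needed.

Applying (9) to single ports, with $\deg_p(\boldsymbol\mu)\le T$ and $2^{-h}\le\eta$, gives $2^{-h}\|G_h(t)\|_\infty\le\eta T/4+90hL$. Each coordinate of (11) then has absolute value at most
$$\eta T/4+90h^2L+14L\le\eta T/4+100h^2L\le\eta T/2.$$
Hence the batch is accepted.

We used at most $2h+1\le2/\eta$ events. The probability of rejection is therefore at most $(2/\eta)\cdot4N^{3/2}(\eta/n)^{K_0}\le(\eta/n)^{K_0-4}$. ∎

### Appendix E: Proof of Lemma 7

Let $X_t$ be the number of chunks added in frame $t$. Since $\mathbf D_t\le\mathbf A_{t-1}+\mathbf A_t$,
$$X_t\le\mathbf 1\{\mathbf D_t\text{ is rejected}\}\Big(1+\frac{4\Delta(\mathbf A_{t-1}+\mathbf A_t)}{\eta T}\Big).$$
Each $\deg_p(\mathbf A_t)$ is a sum of independent $[0,1]$-valued terms, or a Poisson limit of such sums, with mean at most $T+1$. Hence $\mathbb Ee^{\Delta(\mathbf A_t)}\le Ne^{(e-1)(T+1)}\le e^{5T}$. It follows that $\|\Delta(\mathbf A_t)\|_8\le KT$, where $\|\cdot\|_r$ is the $L^r$ norm and $K$ does not depend on $K_0$.

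By Hölder's inequality and Lemma 6, $\|X_t\|_4\le K\eta^{(K_0-4)/8-1}$. Since $\eta\le1/4$, we can fix $K_0$ so that $\|X_t\|_4\le\eta$.

The variable $X_t$ depends only on the frames in $(t-2^h,t]$, and frames remain independent under the conditioning. So the $X_t$ in each residue class modulo $2^h\le2/\eta$ are independent. Let $U_m=X_t+\dots+X_{t-m+1}$. Then $\mathbb EU_m\le m/4$. Within one residue class, the centered sum has fourth moment at most $3m^2(2\eta)^4$. Minkowski's inequality then gives $\|U_m-\mathbb EU_m\|_4\le6\sqrt m$.

One chunk leaves the queue per frame whenever it is nonempty. Thus
$$W_t=\max_{m\ge1}(U_m-m+1)\le1+\sum_{i\ge0}(U_{2^{i+1}}-2^i)^+.$$
Using $(v-a)^+\le v^4/a^3$ with $a=2^{i-1}$, we conclude that
$$\mathbb EW_t\le1+\sum_{i\ge0}\frac{6^4\,4^{i+1}}{8^{i-1}}\le K.\qquad∎$$

### Appendix F: Proof of Theorem 9

**Part (i).** In each slot, a single source draws a diagonal matrix and emits it if it is nonzero. The diagonal entries are independent, equal to 2 with probability $(1-\epsilon)/2$ and to 0 otherwise.

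Under any policy, the $n$ diagonal queues dominate independent reflected random walks. Their stationary tails are $r^k$, where $r=(1-\epsilon)/(1+\epsilon)\ge e^{-3\epsilon}$. Take $k=\lfloor\log n/(3\epsilon)\rfloor\ge\log n/(6\epsilon)$. Then $r^k\ge1/n$, so the stationary maximum is at least $k$ with probability at least $1/2$.

A queue of length $k$ contains packets from at least $k/2$ coflows. The long-run mean number of unfinished coflows is therefore at least $k/4$. At most one coflow arrives per slot, so the mean delay is at least $k/4\ge\log n/(24\epsilon)$.

**Part (ii).** Label the inputs, and also the outputs, by $\{-1,1\}^d$. Write $x_p$ for the label of port $p$. In each slot, with probability $1-\epsilon$, a single source picks a coordinate $k$ and a sign $\varsigma$ uniformly at random. Every input whose $k$th coordinate is $\varsigma$ then receives two packets, addressed to the output with that coordinate reversed. The arrivals $a_p(t)$ at any port lie in $\{0,2\}$ and have mean $1-\epsilon$.

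Write $\bar Q=n\kappa/\epsilon$. We may assume $\kappa\le\sqrt d$, since otherwise we are done. Let $Q_p(t)$ be the backlog at $p$, and let $w_p(t)$ indicate that $p$ transfers no packet in slot $t$. Then
$$Q_p(t+1)=Q_p(t)+a_p(t)-1+w_p(t).$$
Below, "average" means the upper limit of the expectation averaged over time and ports. The average of $Q_p$ is $\kappa/\epsilon$. Since backlogs grow by at most two per slot, $Q_p(M)^2\le4\sum_{t\le M}Q_p(t)$. So $\mathbb EQ_p(M)=o(M)$, and the average of $w_p$ is $\epsilon$.

*Idling at a large backlog.* Put $\Theta=d/\epsilon$. By convexity,
$$(Q_p(t+1)-\Theta)^+\ge(Q_p(t)-\Theta)^++\mathbf 1\{Q_p(t)>\Theta\}(a_p(t)-1+w_p(t)).$$
The arrival $a_p(t)$ is independent of $Q_p(t)$. Summing over $t$ and using Markov's inequality, the average of $w_p\mathbf 1\{Q_p>\Theta\}$ is at most $\kappa/\Theta\le\epsilon/\sqrt d$.

*Idling at a small backlog.* Consider a window of $\tau=\lfloor1/(900\epsilon^2\log d)\rfloor$ slots. For large $d$, we have $2d\le\tau\le\epsilon^{-2}$. Let $I_p$ count the idle slots of the window in which $Q_p\le\Theta$. Apply the recursion up to the last such slot. This bounds $I_p$ by $\Theta+1$ plus the largest partial sum of $1-a_p(s)$ from the start of the window. Doob's inequality gives
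$$\|I_p\|_2\le\Theta+1+\epsilon\tau+2\sqrt\tau\le2d/\epsilon.$$

*Comparison with the fluctuations.* Define $Z(t)=\frac1{2n}\sum_p\pm Q_p(t)x_p$, with sign $+$ at inputs and $-$ at outputs. The two labels of a packet differ in one coordinate, so $\|Z(t)\|_1\le\frac1n\sum_{ij}q_{ij}(t)$.

An arrival adds $\varsigma$ to coordinate $k$ of $Z$. Let $G$ be the sum of these increments over the window. Each coordinate of $G$ has variance $s=\tau(1-\epsilon)/d\ge1$ and fourth moment at most $4s^2$. By Hölder's inequality,
$$\mathbb E\|G\|_1\ge d\sqrt s/2\ge\sqrt{\tau d}/3.$$

Choose $v\in\{-1,1\}^d$ with $\langle v,G\rangle=\|G\|_1$. Since $\sum_p\pm x_p=0$, the recursion gives
$$\|G\|_1\le\|Z(t)\|_1+\|Z(t+\tau)\|_1+\frac1{2n}\sum_p|\langle v,x_p\rangle|\sum_{t\le t'<t+\tau}w_p(t').$$
We always have $|\langle v,x_p\rangle|\le d$. By Hoeffding's inequality, it exceeds $4\sqrt{d\log d}$ for at most a fraction $2d^{-8}$ of the ports. At those ports, use the two idling bounds, with Cauchy–Schwarz for $I_p$. The average of the last term is then at most
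$$4\sqrt{d\log d}\,\epsilon\tau+\sqrt d\,\epsilon\tau+d\cdot\frac{2d}\epsilon\cdot\sqrt{2d^{-8}}\le\frac{\sqrt{\tau d}}6+\frac1\epsilon.$$
Hence $2\kappa/\epsilon\ge\sqrt{\tau d}/6-1/\epsilon$. For large $d$, this gives $\kappa\ge K^{-1}\sqrt{d/\log d}$. ∎
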